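\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{ex}[thm]{Example}

\def\O{{\mathcal O}}
\def\M{{\mathcal M}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Ga{{\mathbb G}_a}
\def\Gm{{\mathbb G}_m}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fg{{\mathfrak g}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Tot}{Tot}

\title{Singularities of rings of invariants}
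\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the singularities of finitely generated rings of invariants of
algebraic groups acting on affine space over an algebraically closed field.
Up to a smooth factor, (1) the singularities arising from linear
representations are exactly the normal ones and (2) those arising from
unipotent groups are exactly the normal quasi-Gorenstein ones. Each of the
latter arises both from a linear representation of a vector group and from a
locally trivial triangular action of the additive group.
\end{abstract}

\maketitle

\section{Introduction}

Invariant theory is a standard source of rings with mild singularities. If $V$
is a representation of a linearly reductive group $G$, then $k[V]^G$ is
Cohen-Macaulay by the theorem of Hochster and Roberts \cite{HR}. In
characteristic zero its singularities are rational \cite{boutot} and even of
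klt type \cite{BGLM}. For other groups $k[V]^G$ need not be finitely generated
\cite{nagata}, but it often is, and one can ask which restrictions on its
singularities remain. We show that normality is the only one:

\begin{thm}\label{normal}
The following conditions on a singularity $A$ are equivalent.
\begin{enumerate}
\item[(a)] $A$ is normal.
\item[(b)] $A$ occurs in a finitely generated ring of invariants of an
algebraic group acting on an affine space.
\item[(c)] $A$ occurs in a finitely generated ring of invariants of a linear
representation of a group $\Ga^r \rtimes \Gm$.
\item[(d)] $A$ occurs in a finitely generated ring of invariants of
$\Ga \times \Gm$ acting on an affine space.
\end{enumerate}
\end{thm}

Here a {\em singularity} is the completed local ring of a variety at a closed
point. It {\em occurs} in a finitely generated algebra $R$, or on $\Spec R$, if
$\widehat R_\fm \cong A[[t_1,\dots,t_s]]$ for some maximal ideal $\fm$ and some
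$s \geq 0$. Thus Theorem \ref{normal} is a form of Murphy's law in the sense of
Vakil \cite{vakil}.

Failure of the Cohen-Macaulay property has been studied mainly in positive
characteristic. Kemper proved that every reductive group which is not linearly
reductive has a ring of invariants which is not Cohen-Macaulay \cite{kemper},
and Kohls showed that the difference between dimension and depth can be made as
large as one likes \cite{kohls}. Much less has been known in characteristic
zero, where Kohls reports an unsuccessful search for a single example which is
not Cohen-Macaulay \cite{kohlsthesis}. The natural groups to try are the
unipotent ones. Their rings of invariants are factorial, so the singularities
are {\em quasi-Gorenstein}, meaning that the canonical module is free. Again
there is no further restriction:

\begin{thm}\label{unipotent}
The following conditions on a singularity $A$ are equivalent.
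\begin{enumerate}
\item[(a)] $A$ is normal and quasi-Gorenstein.
\item[(b)] $A$ occurs in a finitely generated ring of invariants of a unipotent
group acting on an affine space.
\item[(c)] $A$ occurs in a finitely generated ring of invariants of a linear
representation of a group $\Ga^r$.
\item[(d)] $A$ occurs in a finitely generated ring of invariants of a locally
trivial triangular action of $\Ga$ on an affine space.
\end{enumerate}
\end{thm}

An action of $\Ga$ on $\A^N$ is {\em triangular} if it has the form
$x_i \mapsto x_i + f_i(t,x_1,\dots,x_{i-1})$. It is {\em locally trivial} if
$\A^N$ is covered by stable affine open sets which are trivial $\Ga$-torsors.
In characteristic zero, part (d) describes the singularities of finitely
generated kernels of locally nilpotent derivations of polynomial rings.
Particular singular kernels were known, such as the hypersurfaces $u^mv=F(z,t)$
of Bhatwadekar, Gupta and Lokhande \cite{BGL}. In the opposite direction,
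Deveney and Finston noted restrictions on the singularities coming from
triangular actions \cite{DF}. By Theorem \ref{unipotent}, only condition (a)
survives once smooth factors are allowed.

The two theorems are proved together. We project a model of $A$ to codimension
two and use the Serre construction to write the image as the degeneracy locus
of a map $\sigma$. We then add to $\sigma$ terms which vanish to high order
along a small base locus, with indeterminate coefficients. Near the singularity
the resulting family is formally trivial, while away from the base locus its
equations are linear in the new coefficients, and this lets us recognize its
normalized total space as a quotient. For hypersurfaces, the technique of
combining a base locus supported on the singular set with a determinacy lemma
is used by Brevik and Nollet to construct factorial rings with a given
completion \cite[Theorem 1.2]{BN}; see \cite{PS,PvS} for earlier work on
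isolated singularities. For the parts (d) we also use Winkelmann's action of
$\Ga$ on $\A^5$ \cite{winkelmann}.

We give one application to Lie algebras. Panyushev showed that for the
nilradical $\mathfrak n$ of a parabolic subalgebra of a complex simple Lie
algebra, the ring $\Sym(\mathfrak n)^{\mathfrak n}$ is finitely generated with
rational singularities \cite[Theorem 6.7]{panyushev}. This ring is isomorphic
to the center of the enveloping algebra. By contrast, every normal
quasi-Gorenstein singularity in characteristic zero occurs in the center of the
enveloping algebra of some two-step nilpotent Lie algebra
(Corollary \ref{lie}).

The ground field $k$ is algebraically closed, of any characteristic unless
stated otherwise. Varieties are integral, and algebraic groups are linear and
reduced. An open subset of a variety is {\em big} if its complement has
codimension at least two. We often use the fact that regular functions on a big
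open subset of a normal variety extend to the whole variety.

\section{Degeneracy loci}

This section disposes of the easy implications in the two theorems and
constructs the varieties which will turn out to be quotients. In each theorem
(c) and (d) are special cases of (b), and (b) implies (a) by the following
standard facts.

\begin{prop}\label{necessary}
Let $G$ act on $\A^N$ with $R=k[\A^N]^G$ finitely generated, and let $A$ occur
in $R$. Then $A$ is normal. If $G$ has no nontrivial characters, then $A$ is
quasi-Gorenstein.
\end{prop}

\begin{proof}
The ring $R$ is the intersection of $k[\A^N]$ with a field, so it is normal. By
excellence $\widehat R_\fm \cong A[[t_1,\dots,t_s]]$ is normal, hence so is
$A$.

Suppose that $G$ has no nontrivial characters. The group permutes the
components of the divisor of any nonzero invariant. An equation for the union
of one orbit of components is semi-invariant, hence invariant, and it is a
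prime element of $R$. Every nonconstant invariant is a product of such
equations, so $R$ is factorial and $\omega_R$ is free. Therefore
$\omega_A[[t_1,\dots,t_s]] \cong \omega_R \otimes_R \widehat R_\fm$ is free,
and so is $\omega_A$.
\end{proof}

It remains to prove that (a) implies (c) and (d). For the rest of the paper we
fix a normal singularity $A$ and an integer $e \in \{1,2\}$, where {\em $e=1$
is allowed only if $A$ is quasi-Gorenstein}. The choice $e=1$ will give Theorem
\ref{unipotent} and $e=2$ will give Theorem \ref{normal}. After adjoining
variables we may assume that $n=\dim A \geq 2$.

\begin{lem}\label{model}
There are a normal projective variety $P$, a point $o \in P$ with
$\widehat \O_{P,o} \cong A$, a very ample line bundle $L$, an integer $l$, and
$e$ sections $\eta_i \in H^0(P,\omega_P \otimes L^l)$ which generate this sheaf
on a big open set.
\end{lem}

\begin{proof}
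Normalizing a projective model of $A$ gives a normal projective variety $P_0$
and a point $o_0$ with completed local ring $A$. Let $L_0$ be very ample on
$P_0$. If $e=2$, take $P=P_0$, $L=L_0$ and two general sections of
$\omega_P \otimes L^l$ with $l \gg 0$.

If $e=1$, then $\omega_{P_0}$ is invertible near $o_0$. We first make the
canonical sheaf invertible everywhere. Put $\M=\omega_{P_0} \otimes L_0^{-j}$
with $j \gg 0$ and choose general elements $\beta \in \Hom(\M,\O)$ and
$\gamma \in \Hom(\M \otimes \M,\O)$. The rule
\[
m \cdot m' = \gamma(m \otimes m') + \beta(m)m'
\]
makes $\O \oplus \M$ a commutative algebra, as one checks at the generic point.
Let $\mu: P_1 \to P_0$ be its spectrum, which is connected because $H^0(\M)=0$.
Where $\M$ is invertible, $P_1$ is the hypersurface $t^2=\beta t+\gamma$ in the
total space of $\M^{-1}$. Since $\beta^2+4\gamma$ does not vanish at $o_0$, the
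map $\mu$ is \'etale over $o_0$.

Because $j \gg 0$, the $1$-jets of $\beta$ and $\gamma$ at any smooth point of
$P_0$ can be prescribed. At a given point of the total space over the smooth
locus, the conditions for $P_1$ to be singular are
\[
2t=\beta, \qquad t^2=\beta t+\gamma, \qquad t\,d\beta+d\gamma=0.
\]
These are $n+2$ independent affine linear conditions on $(\beta,\gamma)$, and
the total space has dimension $n+1$. Thus $P_1$ is smooth over the smooth locus
of $P_0$. As $\O \oplus \M$ is reflexive, $P_1$ satisfies $S_2$ and is a normal
variety. Adjunction gives
$\omega_{P_1} \cong \mu^*(\omega_{P_0} \otimes \M^{-1}) = \mu^* L_0^j$ on a big
open set, hence $\omega_{P_1} \cong \mu^* L_0^j$ everywhere.

Now choose a very ample $L_1$ on $P_1$ with $\omega_{P_1} \otimes L_1$ very
ample, and let $P \subset P_1 \times \P^1$ be a general member of
$|L_1 \boxtimes \O(3)|$. A general hyperplane section of a normal projective
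variety of dimension at least two is a normal variety \cite{seidenberg}, so $P$
is one. By adjunction $\omega_P$ is the restriction of
$(\omega_{P_1} \otimes L_1) \boxtimes \O(1)$, which is very ample. Fix
$o_1 \in \mu^{-1}(o_0)$. Then $P$ meets $\{o_1\} \times \P^1$ in three distinct
points, at which $P \to P_1$ is \'etale. Let $o$ be one of them and take
$L=\omega_P$, $l=-1$ and $\eta_1=1$.
\end{proof}

The next step is the Serre construction ({\em cf.} \cite[$\S 4$]{hartshorne}),
applied to the cone over a general projection of $P$.

\begin{prop}\label{serre}
Let $S=k[x_0,\dots,x_{n+2}]$ and $B=\Spec S$. There are a homogeneous prime
ideal $I$ of height two, a proper homogeneous ideal $J \supset I$ of height at
least four, and an exact sequence of graded modules
\begin{equation}\label{extension}
0 \to S^e \stackrel{\sigma}{\to} E \to I(l') \to 0
\end{equation}
with the following properties, where $X=V(I)$ and $\Sigma=V(J)$.
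\begin{enumerate}
\item[(a)] $X \setminus \Sigma$ is smooth and $E$ is locally free on
$B \setminus \Sigma$.
\item[(b)] $A$ occurs on the normalization of $X$.
\end{enumerate}
\end{prop}

\begin{proof}
In the notation of Lemma \ref{model}, $n+3$ general sections of $L$ define a
finite map $\pi: P \to \P^{n+2}$. Failure to embed a given subscheme of length
two means that a $2 \times (n+3)$ matrix has rank at most one, a condition of
codimension $n+2$. The length two subschemes of the smooth locus of $P$ form a
family of dimension $2n$, so those not embedded by $\pi$ form a family of
dimension at most $n-2$. Hence there is a closed set
$\overline \Sigma \subset \pi(P)$ of dimension at most $n-2$ over whose
complement $P$ is smooth, $\pi$ is a closed immersion and the $\eta_i$
generate. Let $X$ and $\Sigma$ be the affine cones over $\pi(P)$ and
$\overline \Sigma$, both including the origin. Away from the origin the
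normalization of $X$ is a $\Gm$-bundle over $P$, which gives (b).

Put $D=\Ext^1_S(I,S)=\Ext^2_S(S/I,S)$. If $f,g \in I$ is a regular sequence,
then $D \cong \Hom_S(S/I,S/(f,g))$. The ideal $J$ contains a regular sequence
of length two on $S/(f,g)$, which is then regular on $D$ as well. Therefore
\[
D = H^0(B \setminus \Sigma, \widetilde D) =
\bigoplus_{j} H^0\bigl(\pi(P) \setminus \overline \Sigma,\ \omega(j+n+3)\bigr).
\]
The $\eta_i$ thus give homogeneous elements of $D$ of equal degree which
generate $D$ off $\Sigma$. Let (\ref{extension}) be the extension they define.
Then $\Ext^1_S(E,S)$ is the quotient of $D$ by the $\eta_i$, so it vanishes off
$\Sigma$. Off $\Sigma$ the ideal $I$, and hence $E$, has projective dimension
at most one. It follows that $E$ is locally free there.
\end{proof}

We keep this notation from now on, and write $F=S^e$ and $H=\Hom_S(F,E)=E^e$.
The module $E$ is torsion free of rank $e+1$. At a point outside $X$ the map
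$\sigma$ is split injective. At a point of $X \setminus \Sigma$ the resolution
(\ref{extension}) is the direct sum of a Koszul complex and a trivial complex,
so in suitable local bases
\begin{equation}\label{normalform}
\sigma = \begin{pmatrix} f_1 \\ f_2 \end{pmatrix} \quad (e=1), \qquad
\sigma = \begin{pmatrix} 1 & 0 \\ 0 & f_1 \\ 0 & f_2 \end{pmatrix} \quad (e=2),
\end{equation}
where $f_1,f_2$ generate $I$ locally and have independent differentials.

\begin{defn}\label{loci}
Let $\tau_0,\dots,\tau_m \in H$ and assume that $\tau_1,\dots,\tau_m$ generate
$H$ off $\Sigma$. Let $Y^\circ \subset (B \setminus \Sigma) \times \A^m$ be the
subscheme defined by the $e \times e$ minors of
\[
\tau(a)=\tau_0+a_1\tau_1+\dots+a_m\tau_m.
\]
If $e=1$, put $\Gamma=\{1\}$ and $\widetilde Y^\circ=Y^\circ$. If $e=2$, put
$\Gamma=\Gm$ and
\[
\widetilde Y^\circ = \{(b,a,\lambda,u) : b \in B \setminus \Sigma,\
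a \in k^m,\ \lambda \in k^2,\ u \in E(b),\ \tau(a)(b)=u \otimes \lambda\},
\]
where $E(b)$ is the fiber at $b$ and
$u \otimes \lambda=(\lambda_1u,\lambda_2u)$. Here $s \in \Gamma$ acts by
$(\lambda,u) \mapsto (s\lambda,s^{-1}u)$.
\end{defn}

\begin{lem}\label{finite}
The scheme $Y^\circ$ is a normal variety. Let
$Y=Y(\tau_0;\tau_1,\dots,\tau_m)$ be the normalization of its closure in
$B \times \A^m$. Then $Y^\circ$ is big in $Y$ and
$\O(\widetilde Y^\circ)^\Gamma=\O(Y)$. In particular this ring is finitely
generated.
\end{lem}

\begin{proof}
Over $B \setminus \Sigma$ the map $(\tau_1,\dots,\tau_m): \O^m \to H$ is a
surjection of vector bundles. Let $C$ be its kernel and $\kappa$ the rank of
$C$. On an open set where $E$ and $C$ are free and the surjection has a
splitting $j$, the formula
\begin{equation}\label{chart}
a=j(h-\tau_0)+c, \qquad h \in H(b),\ c \in C(b)
\end{equation}
gives fiber coordinates $(h,c)$ with $\tau(a)=h$. Thus
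$Y^\circ \to B \setminus \Sigma$ is locally trivial with fiber
$\Delta \times \A^\kappa$, where $\Delta$ is the origin in $k^2$ if $e=1$ and
the variety of $3 \times 2$ matrices of rank at most one if $e=2$. In the
second case $k[\Delta]=k[u_i\lambda_j]=k[u,\lambda]^{\Gm}$. In both cases
$\Delta$ is a normal variety of codimension two. Hence $Y^\circ$ is a normal
variety of dimension $\dim B+m-2$ and
$\O(\widetilde Y^\circ)^\Gamma=\O(Y^\circ)$. Finally $Y \setminus Y^\circ$ is
finite over $\Sigma \times \A^m$, which has dimension at most $\dim B+m-4$.
\end{proof}

\section{Power series and finite determinacy}

Our aim in this section is to show that $A$ occurs on
$Y(\sigma;\tau_1,\dots,\tau_m)$ when the $\tau_i$ vanish to high order along
$\Sigma$. Determinacy statements of this kind are classical for functions
\cite{tougeron}. We give a full proof because the module $E$ need not be free
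along $\Sigma$ and the characteristic is arbitrary.

\subsection{Changes of frame}

Let $a=(a_1,\dots,a_m)$ be variables. A {\em change of frame} over $k[[a]]$ is
a triple $g=(\varphi,\varphi_F,\varphi_E)$, where $\varphi$ is a
$k[[a]]$-algebra automorphism of $S[[a]]$, the maps $\varphi_F$ and $\varphi_E$
are $\varphi$-semilinear automorphisms of $F[[a]]$ and $E[[a]]$, and all three
are the identity modulo $(a)$. To give $g$ is the same as to give a $k$-algebra
map $S \to S[[a]]$ and semilinear maps $F \to F[[a]]$ and $E \to E[[a]]$, each
reducing to the identity. Changes of frame form a group, which acts
semilinearly on $H[[a]]$ by
$g\tau=\varphi_E \circ \tau \circ \varphi_F^{-1}$.

When $g$ is a change of frame in one variable $t$, we write
\[
g\tau=\tau+t\,g_1(\tau)+t^2g_2(\tau)+\cdots \qquad (\tau \in H).
\]
For $h \in (a)S[[a]]$, substituting $h$ for $t$ in the images of $S$, $F$ and
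$E$ gives a change of frame $g(h)$ over $k[[a]]$, and
$g(h)\tau=\tau+\sum_{i \geq 1} h^i g_i(\tau)$ for $\tau \in H$. Since
$(gg')_1=g_1+g'_1$ and $g(st)_1=s\,g_1$ for $s \in S$, the set
\[
T=\{g_1(\sigma) : g \text{ is a change of frame over } k[[t]]\}
\]
is an $S$-submodule of $H$.

\begin{lem}\label{tangent}
There is an integer $\nu \geq 1$ such that $J^\nu H \subset T$.
\end{lem}

\begin{proof}
By Nakayama's lemma it suffices to show that $T$ spans $H(b)$ for each closed
point $b \notin \Sigma$. Choose $f \in S$ with $f(b) \neq 0$ such that $E_f$ is
free. Fix bases of $F_f$ and $E_f$; if $b \in X$, choose $f$ and the bases so
that $\sigma$ has the form (\ref{normalform}). With $S_f$ in place of $S$ we
have the following changes of frame:
\begin{enumerate}
\item[(i)] $(1,1,1+t\alpha)$ with $\alpha \in \End E_f$, for which
$g_1(\sigma)=\alpha\sigma$;
\item[(ii)] $(1,1+t\beta,1)$ with $\beta \in \End F_f$, for which
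$g_1(\sigma)=-\sigma\beta$;
\item[(iii)] the translation $x_i \mapsto x_i+t$, acting on $F_f$ and $E_f$ by
fixing the chosen bases, for which $g_1(\sigma)=\partial\sigma/\partial x_i$.
\end{enumerate}
Types (i) and (ii) span the space of linear maps $F(b) \to E(b)$ which carry
the kernel of $\sigma(b)$ into its image. If $b \notin X$, this is all of
$H(b)$. If $b \in X$, it is the space of matrices with zeros in the positions
of $f_1$ and $f_2$, and type (iii) supplies the rest because $df_1$ and $df_2$
are independent.

It remains to clear denominators. When $x_i \mapsto x_i+t$ is applied to an
element of $f^{-d}S$, the coefficient of $t^j$ lies in $f^{-d-j}S$. So for each
$g$ in the list and each $v \in E \subset E_f$, there is an integer $c$ such
that the coefficient of $t^j$ in $\varphi_E(v)$ lies in $f^{-cj}E$ for all
$j \geq 1$. The same holds for $F$. Take $c$ large enough for finite sets of
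generators of $E$ and $F$. Then $g(f^ct)$ carries $S$, $F$ and $E$ into
$S[[t]]$, $F[[t]]$ and $E[[t]]$, so that $f^cg_1(\sigma) \in T$.
\end{proof}

Fix such a $\nu$ and put $M=J^{2\nu}H$.

\begin{lem}\label{determinacy}
For each $\rho \in \sigma+(a)M[[a]]$ there is a change of frame
$g=(\varphi,\varphi_F,\varphi_E)$ with $g\rho=\sigma$ and
$\varphi(J[[a]])=J[[a]]$.
\end{lem}

\begin{proof}
Write $M_d=(a)^dM[[a]]$ and suppose that $\rho \in \sigma+M_d$ with $d \geq 1$.
Modulo $M_{d+1}$ the difference $\rho-\sigma$ is a finite sum of terms $h\tau$,
where $\tau \in J^\nu H$ and $h$ is an element of $J^\nu$ times a monomial of
degree $d$ in the $a_i$. Consider one such term. By Lemma \ref{tangent} there
is a change of frame $g$ over $k[[t]]$ with $g_1(\sigma)=-\tau$. Since
$h^iH \subset M_{2d}$ for $i \geq 2$, we have
\[
g(h)\sigma \equiv \sigma-h\tau \pmod{M_{d+1}}.
\]
The ring automorphism of $g(h)$ is the identity modulo $h$, so it carries
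$J[[a]]$ into itself. By semilinearity $g(h)$ carries $M[[a]]$ into itself. As
$g(h)$ is the identity modulo $(a)^d$, it follows that $g(h)-1$ maps $M[[a]]$
into $M[[a]] \cap (a)^dH[[a]]=M_d$, and therefore maps $M_d$ into $M_{2d}$.
Applying this to $\rho-\sigma$ gives
\[
g(h)\rho \equiv \rho-h\tau \pmod{M_{d+1}}.
\]

Removing the terms one at a time, we find a change of frame which is the
identity modulo $(a)^d$, carries $J[[a]]$ into itself and moves $\rho$ into
$\sigma+M_{d+1}$. Do this for $d=1,2,\dots$ in turn. The composites converge
$(a)$-adically to a change of frame which takes $\rho$ to $\sigma$ and
satisfies $\varphi(J[[a]]) \subset J[[a]]$. Equality holds because $\varphi$ is
an automorphism of a Noetherian ring.
\end{proof}

\subsection{Application to degeneracy loci}

Choose homogeneous generators $\tau_1,\dots,\tau_m$ of $M$, to be kept for the
rest of the paper. They generate $H$ off $\Sigma$, so Lemma \ref{finite}
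applies to them.

\begin{prop}\label{occurs}
The singularity $A$ occurs on $Y(\sigma;\tau_1,\dots,\tau_m)$.
\end{prop}

\begin{proof}
Put $\rho=\sigma+\sum a_i\tau_i$ and let $\fp \subset S[a]$ be the ideal of the
closure $\overline Y$ of $Y^\circ$. Where $E$ is free, the first Fitting ideal
of the cokernel of a map $F \to E$ is its ideal of $e \times e$ minors. Since
$Y^\circ$ is reduced and $I$ is a prime not containing $J$, we obtain the
saturations
\[
\fp=(\Fitt_1(\coker \rho):J^\infty), \qquad
I=(\Fitt_1(\coker \sigma):J^\infty).
\]
Fitting ideals and saturations commute with the flat extensions from $S[a]$ and
$S$ to $S[[a]]$. Over $S[[a]]$, the change of frame of Lemma \ref{determinacy}
induces a $\varphi$-semilinear isomorphism $\coker \rho \to \coker \sigma$, and
$\varphi$ preserves $J[[a]]$. Therefore $\varphi(\fp S[[a]])=I[[a]]$. As
$\varphi$ is the identity modulo $(a)$, it induces isomorphisms
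\[
\widehat \O_{\overline Y,(b,0)} \cong \widehat \O_{X \times \A^m,(b,0)}
\qquad (b \in X).
\]
By excellence, the normalization of a completed local ring of a variety is the
product of the completed local rings of its normalization at the points above.
Thus every singularity of the normalization of $X$ occurs on $Y$, and we
conclude by Proposition \ref{serre} (b).
\end{proof}

\section{Invariants of linear representations}

Here we prove that (a) implies (c) in both theorems. As in Nagata's examples
\cite{nagata}, the vector group will translate one set of variables by linear
forms in the others. We write $\Tot$ for the total space of a vector bundle.

\begin{lem}\label{linear}
Let $V_0$ be a representation of $\Gamma$ and give $R=k[V_0]$ its standard
grading. Let $K$ be a finitely generated graded $R$-module with a compatible
action of $\Gamma$ preserving degrees. Assume that $K$ is locally free on a big
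$\Gamma$-stable open set $\Omega \subset V_0$ which does not contain the
origin. Then there are a representation $W$ of $\Gamma$ and a $\Gamma$-stable
subspace $U \subset \Hom(V_0,W)$ such that
\[
k[V_0 \oplus W]^{U \rtimes \Gamma} \cong \O(\Tot K|_\Omega)^\Gamma,
\]
where $\xi \in U$ acts by $(x,w) \mapsto (x,w+\xi(x))$.
\end{lem}

\begin{proof}
For $d \gg 0$ the truncation $K_{\geq d}$ has a linear free resolution
\cite{EG}. Put $W=K_d$ and let $U$ be the kernel of the multiplication map from
$R_1 \otimes W=\Hom(V_0,W)$ to $K_{d+1}$. Then
\[
R \otimes U \to R \otimes W \to K_{\geq d} \to 0
\]
is exact and $\Gamma$-equivariant. The module $K/K_{\geq d}$ is supported at
the origin, so for $x \in \Omega$ we have $K(x)=W/\{\xi(x) : \xi \in U\}$.
Hence $\Omega \times W \to \Tot K|_\Omega$ is a surjection of vector bundles
whose fibers are the $U$-orbits. It is locally a projection, so
\[
\O(\Tot K|_\Omega)=\O(\Omega \times W)^U=k[V_0 \oplus W]^U.
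\]
Now take $\Gamma$-invariants.
\end{proof}

\begin{ex}
The whole argument can be seen in the hypersurface
$ax^d+by^d+cz^d=0$ in $\A^6$, with $d$ prime to the characteristic. Off the
codimension two locus $x=y=z=0$ it is the total space of the bundle of syzygies
of $x^d,y^d,z^d$. It is therefore normal, and its coordinate ring is a ring of
invariants of a vector group by Lemma \ref{linear}. At the point where
$a=b=c=1$ and $x=y=z=0$, we can absorb $d$th roots of $a,b,c$ into $x,y,z$ to
exhibit the cone over the Fermat curve of degree $d$.
\end{ex}

\begin{thm}\label{linearthm}
There is a linear representation $V$ of a group $G=\Ga^r \rtimes \Gamma$ such
that $k[V]^G$ is finitely generated and $A$ occurs in $k[V]^G$.
\end{thm}

\begin{proof}
Apply Definition \ref{loci} and Lemma \ref{finite} to the family
$a_0\sigma+\sum_{i \geq 1} a_i\tau_i$, so that
$Y=Y(0;\sigma,\tau_1,\dots,\tau_m)$. The open subset $a_0 \neq 0$ of $Y$ is
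isomorphic to $Y(\sigma;\tau_1,\dots,\tau_m) \times \Gm$, so $A$ occurs on $Y$
by Proposition \ref{occurs}. Since $\O(Y)=\O(\widetilde Y^\circ)^\Gamma$, it is
enough to write $\widetilde Y^\circ$ as a total space to which Lemma
\ref{linear} applies.

If $e=1$, take $V_0=B$ and $\Omega=B \setminus \Sigma$, and let $K$ be the
kernel of $(\sigma,\tau_1,\dots,\tau_m): S^{m+1} \to H$.

If $e=2$, take $V_0=B \times k^2$, so that $R=S[\lambda_1,\lambda_2]$, and
$\Omega=(B \setminus \Sigma) \times k^2$. Let $K$ be the kernel of
\[
R^{m+1} \oplus (E \otimes_S R) \to H \otimes_S R, \qquad
(a,u) \mapsto a_0\sigma+\sum_{i \geq 1} a_i\tau_i-u \otimes \lambda.
\]
This map is equivariant for the action
$(\lambda,u) \mapsto (s\lambda,s^{-1}u)$ of $\Gamma$.

In both cases the map is homogeneous once the summands of its source are
suitably shifted, and over $\Omega$ it is a surjection of vector bundles. Thus
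$K$ is graded and locally free on $\Omega$, and
$\Tot K|_\Omega=\widetilde Y^\circ$ by definition.
\end{proof}

\begin{ex}
Let $Z$ be an abelian variety of dimension $g \geq 2$, and let $A$ be the
completion at the vertex of the section ring of an ample line bundle on $Z$.
Then $A$ is normal and quasi-Gorenstein of dimension $g+1$, and it has depth
two because $H^1(Z,\O_Z) \neq 0$. In any characteristic, Theorem
\ref{linearthm} therefore gives a finitely generated ring of invariants $R$ of
a vector group with $\dim R_\fm-\depth R_\fm=g-1$ at some maximal ideal.
\end{ex}

\begin{cor}\label{lie}
Suppose that $k$ has characteristic zero and $A$ is normal and
quasi-Gorenstein. Then there is a two-step nilpotent Lie algebra $\fg$ such
that the center of its enveloping algebra is finitely generated and $A$ occurs
in it.
\end{cor}

\begin{proof}
Take $V=V_0 \oplus W$ and $U$ from the proof of Theorem \ref{linearthm} with
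$e=1$. Choose $x \in V_0$ at which the evaluation map $U \to W$ has maximal
rank, and replace $U$ by a complement to the kernel of this map. The general
orbits, and hence the invariants, are unchanged, and now $\xi \mapsto \xi(x)$
is injective for general $x$.

Let $\fg=U \ltimes V^*$, with $V^*$ an abelian ideal. Then $[\fg,\fg]$ lies in
the central subspace $V_0^*$. An element $\ell \in W^*$ acts on
$\Sym \fg=k[V] \otimes \Sym U$ as the $k[V]$-derivation taking $\xi \in U$ to
$\ell \circ \xi$. By the injectivity above, these derivations span all the
partial derivatives in the $U$-variables over the field $k(V)$. Thus
$(\Sym \fg)^{V^*}=k[V]$ and $(\Sym \fg)^{\fg}=k[V]^U$. For a nilpotent Lie
algebra, symmetrization is an algebra isomorphism from $(\Sym \fg)^{\fg}$ onto
the center of the enveloping algebra \cite[4.8.12]{dixmier}.
\end{proof}

\section{Actions of the additive group}

We finish by proving that (a) implies (d) in both theorems. The tool is the
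following relative form of Winkelmann's action \cite{winkelmann}; see also
\cite{AD}. Let $p,q \in S$ be coprime nonunits, put $Z=V(p,q) \subset B$ and
define
\[
Q=\{py_1+qy_2=z(1+z)\} \subset B \times \A^3.
\]
The map $Q \to B$ is smooth, since $p$, $q$ and $1+2z$ have no common zero on
$Q$. The preimage of $Z$ consists of two disjoint copies of $Z \times \A^2$,
given by $z=0$ and $z=-1$. Let $Q^\circ$ be the complement of the second copy.
Writing $Q_f$ for the open set $f \neq 0$, we have
$Q^\circ=Q_p \cup Q_q \cup Q_{1+z}$.

\begin{lem}\label{wink}
Let $\widetilde Q=B \times \A^3$ have fiber coordinates $w_1,w_2,v$, and let
$\Ga$ act on it over $B$ by
\[
t \cdot (w_1,w_2,v)=\bigl(w_1+tq,\ w_2-tp,\ v-t(1+pw_1+qw_2)\bigr).
\]
Then the formulas
\[
z=pw_1+qw_2, \qquad y_1=(1+z)w_1+qv, \qquad y_2=(1+z)w_2-pv
\]
define a $\Ga$-torsor $\widetilde Q \to Q^\circ$ which is trivial over each of
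$Q_p$, $Q_q$ and $Q_{1+z}$.
\end{lem}

\begin{proof}
The three functions are invariant and satisfy the equation of $Q$. The image
lies in $Q^\circ$ because $p=q=0$ forces $z=0$. Where $p \neq 0$, the functions
$z,y_2$ are fiber coordinates on $Q$ and $z,y_2,w_2$ are fiber coordinates on
$\widetilde Q$, so $-w_2/p$ trivializes the action. Likewise $w_1/q$ does so
where $q \neq 0$. Where $1+z \neq 0$, the formulas $w_1=(y_1-qv)/(1+z)$ and
$w_2=(y_2+pv)/(1+z)$ identify $\widetilde Q$ with $Q \times \A^1$, and
$-v/(1+z)$ trivializes the action.
\end{proof}

We will place the singular variety $Y$ over the deleted copy of
$Z \times \A^2$ and a trivial bundle over the other copy.

\begin{thm}\label{additive}
There is an action of $\Ga \times \Gamma$ on an affine space such that the ring
of invariants is finitely generated and $A$ occurs in it. The action of $\Ga$
is locally trivial and triangular.
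\end{thm}

\begin{proof}
Let $Y=Y(\sigma;\tau_1,\dots,\tau_m)$, with $\widetilde Y^\circ$, $C$, $\kappa$
and $\Delta$ as in Lemma \ref{finite} and its proof.

We first reduce the structure group of $\widetilde Y^\circ$ to a unipotent
group. Choose complete flags in the generic fibers of $E$ and $C$. Flag
varieties being proper, these extend to flags of subbundles over a big open
subset of $B \setminus \Sigma$. After shrinking, we may take this subset to be
$B \setminus Z$, where $Z=V(p,q) \supset \Sigma$ with $p,q$ coprime. The
successive quotients of the flags are line bundles on a big open subset of
affine space, so we may fix trivializations of them. Local bases compatible
with the flags and these trivializations differ by unitriangular matrices.

Use such bases in the charts (\ref{chart}). If $e=1$, then $h=0$ and the fiber
of $\widetilde Y^\circ$ is an affine space $\Phi$ with coordinate $c$. If
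$e=2$, then $h=u \otimes \lambda$ and the fiber is an affine space $\Phi$ with
coordinates $(\lambda,u,c)$. Replacing the splitting $j$ by $j'$ adds
$(j-j')(h-\sigma)$ to $c$. The transition functions therefore take values in
the group $\Theta$ of all transformations
\begin{align*}
c &\mapsto \beta c+c_0 && (e=1),\\
(\lambda,u,c) &\mapsto
\bigl(\lambda,\ \alpha u,\ \beta c+\gamma(u \otimes \lambda)+c_0\bigr) && (e=2),
\end{align*}
where $\alpha,\beta$ are lower unitriangular, $\gamma$ is linear and
$c_0 \in k^\kappa$. This is a connected unipotent group of triangular
automorphisms of $\Phi$. It commutes with $\Gamma$, so it also acts on
$\Phi'=\Spec k[\Phi]^\Gamma=\Delta \times \A^\kappa$. We obtain a
$\Theta$-torsor $\mathcal P$ on $B \setminus Z$ with
\[
\widetilde Y^\circ|_{B \setminus Z}=\mathcal P \times^\Theta \Phi, \qquad
Y|_{B \setminus Z}=\mathcal P \times^\Theta \Phi'.
\]
Since $\Theta$ is an iterated extension of copies of $\Ga$, every
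$\Theta$-torsor on an affine variety is trivial.

Next we glue. Form $Q$ using $p$ and $q$. Then $Q=Q_z \cup Q_{1+z}$, and
$Q_z \cap Q^\circ$ is the preimage of $B \setminus Z$ in $Q_z$. The affine open
set $Q_{z(1+z)}$ maps into $B \setminus Z$, so we may fix a trivialization of
the pullback of $\mathcal P$ to it. Use this to glue the pullback of
$\mathcal P$ on $Q_z \cap Q^\circ$ to the trivial torsor on $Q_{1+z}$,
obtaining a $\Theta$-torsor $\mathcal P^\sharp$ on $Q^\circ$. The same
trivialization glues
\[
Y_1=Y \times_B Q_z \qquad \text{and} \qquad Y_2=Q_{1+z} \times \Phi'
\]
to a scheme $Y^\sharp$ with
$Y^\sharp|_{Q^\circ}=\mathcal P^\sharp \times^\Theta \Phi'$. It is affine and
of finite type over $Q$, hence over $k$.

The map $Y_1 \to Y$ is smooth, and it is surjective because $Q_z \to B$ has the
section $(y_1,y_2,z)=(0,0,-1)$. Over the dense open set $p \neq 0$ it is a
product with $\A^1 \times \Gm$. Thus $Y_1$ is a normal variety, and so is
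$Y^\sharp$. By Proposition \ref{occurs}, $A$ occurs on $Y_1$ and hence on
$Y^\sharp$. The preimage of $Z$ in $Y$ has codimension at least two, since
$Y^\circ$ is big in $Y$ and is a fiber bundle over $B \setminus \Sigma$. The
complement of $Y^\sharp|_{Q^\circ}$ is the preimage of this set in $Y_1$, so
$Y^\sharp|_{Q^\circ}$ is big in $Y^\sharp$.

Finally, let $\Ga \times \Gamma$ act on
\[
\mathcal A=\widetilde Q \times_{Q^\circ} (\mathcal P^\sharp \times^\Theta \Phi)
\]
through the two factors. By Lemma \ref{wink}, $\mathcal A$ is a $\Ga$-torsor
over $\mathcal P^\sharp \times^\Theta \Phi$, trivial over the affine preimages
of $Q_p$, $Q_q$ and $Q_{1+z}$. So the action of $\Ga$ is locally trivial and
\[
\O(\mathcal A)^{\Ga \times \Gamma}
=\O(\mathcal P^\sharp \times^\Theta \Phi)^\Gamma
=\O(Y^\sharp|_{Q^\circ})=\O(Y^\sharp).
\]
The pullback of $\mathcal P^\sharp$ to the affine space $\widetilde Q$ is
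trivial, so $\mathcal A \cong \widetilde Q \times \Phi$ is an affine space.
Because $\Ga$ acts on this pullback by maps of $\Theta$-torsors, its action on
$\widetilde Q \times \Phi$ has the form
\[
t \cdot (x,\phi)=(t \cdot x,\ \theta(t,x)\phi)
\]
for a morphism $\theta: \Ga \times \widetilde Q \to \Theta$. This is
triangular, since the action on $\widetilde Q$ is triangular and $\Theta$
consists of triangular automorphisms.
\end{proof}

Proposition \ref{necessary} and Theorems \ref{linearthm} and \ref{additive}
together prove Theorems \ref{normal} and \ref{unipotent}.

\begin{rmks}
The groups in the parts (d) are as small as possible, and in characteristic
zero the action in Theorem \ref{unipotent} (d) cannot always be linear.

(a) No connected group of dimension one can replace $\Ga \times \Gm$ in Theorem
\ref{normal}. Finitely generated invariants of $\Ga$ are quasi-Gorenstein and
invariants of $\Gm$ are Cohen-Macaulay, while a normal singularity need be
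neither.

(b) In characteristic zero a linear representation $V$ of $\Ga$ extends to
$\mathrm{SL}_2$, and $k[V]^{\Ga} \cong k[V \oplus k^2]^{\mathrm{SL}_2}$
\cite{seshadri}. This ring has rational singularities by \cite{boutot}.
\end{rmks}

The integer $r$ in Theorem \ref{unipotent} (c) depends on $A$ in our
construction. Tevelev has recently shown that finite generation already fails
for linear representations of $\Ga^2$ \cite{tevelev}, which suggests that a
fixed group might suffice.

\begin{ques}
Does every normal quasi-Gorenstein singularity occur in a finitely generated
ring of invariants of a linear representation of $\Ga^2$?
\end{ques}

\end{document}
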